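\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{conj*}{Hyperfocal conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcommand\ringO{\mathcal O}
\newcommand\PSL{\mathrm{PSL}}
\newcommand\PSU{\mathrm{PSU}}
\newcommand\bG{\mathbf G}
\newcommand\bL{\mathbf L}
\newcommand\bB{\mathbf B}
\newcommand\bT{\mathbf T}
\newcommand\bU{\mathbf U}
\newcommand\bV{\mathbf V}
\newcommand\bY{\mathbf Y}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cK{\mathcal K}
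\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\RG{R\Gamma}

\title{Fusion control by normalisers and splendid equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $p\geqslant 13$ be a prime, and let $P$ be a $p$-subgroup of a finite group $G$ whose normaliser controls the $p$-fusion in $G$. We prove that the principal blocks of $G$ and $N_G(P)$ are splendidly Rickard equivalent, provided that no group $\PSU_3(p^n)$ is a composition factor of $G$. The Sylow $p$-subgroups of $G$ need not be abelian. We also prove Rouquier's conjecture on abelian hyperfocal subgroups, in its splendid form, for the principal $p$-blocks of all finite groups. Both results hold for $p=5,7,11$ if finitely many sporadic composition factors are excluded.

The proof uses the classification of finite simple groups. Its main part is the construction, for simple groups with abelian Sylow $p$-subgroups, of Rickard complexes on which all automorphisms act, including outer automorphisms of order divisible by $p$.
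\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a prime $p$ and a complete discrete valuation ring $\ringO$ whose residue field $k$ is algebraically closed of characteristic $p$. Let $D$ be a Sylow $p$-subgroup of a finite group $G$. A subgroup $N\geqslant D$ controls the $p$-fusion in $G$ if every map between subgroups of $D$ that is induced by conjugation in $G$ is induced by conjugation in $N$. One would then like to recover the principal block of $\ringO G$ from that of $\ringO N$. If $N$ is the centraliser of a $p$-subgroup, the two blocks are Morita equivalent by the $Z^*_p$-theorem. Biland \cite{Bi} studies the analogous question for arbitrary blocks, and obtains a stable equivalence under stronger hypotheses. The present article deals with the case where $N$ is the \emph{normaliser} of a $p$-subgroup.

Morita equivalences must then give way to derived equivalences. If $D$ is abelian, $N_G(D)$ controls the fusion by Burnside's theorem, and Brou\'e's conjecture \cite{Br}, as refined by Rickard \cite{Ri96}, predicts a splendid Rickard equivalence. For non-abelian $D$, control of fusion is not sufficient. The Suzuki groups are counter-examples for $p=2$ \cite{Br}. So are $\PSU_3(5)$ and $\PSU_3(7)$ in their defining characteristic, where the centres of the two blocks are not isomorphic \cite{BZ}. What remains of Brou\'e's conjecture for non-abelian Sylow subgroups is one of the main questions of the subject (see \cite{Ro22}). Rouquier \cite[Appendix A.2]{Ro01} has proposed the following answer, which we state for principal blocks.

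\begin{conj*}
Assume that the hyperfocal subgroup $Q=D\cap O^p(G)$ is abelian. Then the principal blocks of $\ringO G$ and $\ringO N_G(Q)$ are splendidly Rickard equivalent.
\end{conj*}

Results in this direction have been obtained for special hyperfocal subgroups, such as cyclic groups and Klein four groups \cite{HKK,Wa,HZZ}. Our first theorem says that, for $p\geqslant 13$, the unitary groups of dimension $3$ are the only possible obstruction to an equivalence with a normaliser that controls the fusion. We count the Tits group among the sporadic groups.

\begin{thm}
\label{thm:fusion}
Let $p\geqslant 5$, and let $P$ be a $p$-subgroup of a finite group $G$ such that $N_G(P)$ controls the $p$-fusion in $G$. Assume that no composition factor of $G$ is a group $\PSU_3(p^n)$ and, if $p\leqslant 11$, that none is a sporadic group of order divisible by $p^2$. Then the principal blocks of $\ringO G$ and $\ringO N_G(P)$ are splendidly Rickard equivalent.
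\end{thm}

For example, if such a group $G$ has a constrained fusion system, then its principal block is splendidly Rickard equivalent to the group algebra of the model of that system. We deduce Theorem \ref{thm:fusion} from the next statement, in which the quotient $G/H$ is arbitrary.

\begin{thm}
\label{thm:normal}
Let $p\geqslant 5$, and let $H$ be a normal subgroup of a finite group $G$. Assume that $H$ has an abelian Sylow $p$-subgroup $Q$ and, if $p\leqslant 11$, that no composition factor of $H$ is a sporadic group of order divisible by $p^2$. Then every block of $\ringO G$ that covers the principal block of $H$ is splendidly Rickard equivalent to its Harris--Kn\"orr correspondent in $\ringO N_G(Q)$.

In particular, for $p\geqslant 13$, the hyperfocal conjecture holds for the principal blocks of all finite groups.
\end{thm}

We do not treat the primes $2$ and $3$, nor the hyperfocal conjecture for arbitrary blocks. The proof depends on the classification of finite simple groups.

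The case $H=G$ of Theorem \ref{thm:normal} is Brou\'e's conjecture for principal blocks. Marcus \cite{Ma96} and Craven and Rouquier \cite{CrR} have reduced that case to simple groups endowed with $p'$-groups of outer automorphisms, over which one can average. Our concern is the case where $p$ divides $|G:H|$. A $p$-element of $G$ may then permute the simple factors of $H$, or act on one of them as a field automorphism. It has to act on a Rickard complex with the correct order, and the Brauer quotient has to be a Rickard complex again.

Sections \ref{sec:notations} and \ref{sec:criterion} define the equivariant equivalences that we need, and show how to obtain one as a direct summand of an induced complex. As in \cite[Lemma 5]{Bi}, the summand is found by lifting an idempotent from a local subgroup. In Section \ref{sec:wreath}, a simplicial tensor power takes care of the permutations of the simple factors.

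Sections \ref{sec:DL} and \ref{sec:field} deal with groups of Lie type in non-defining characteristic. Following Brou\'e and Michel \cite{BM}, we use Deligne--Lusztig varieties, which we select by means of an eigenvector as in \cite{HN}. We prove a vanishing theorem for morphisms between their cohomology complexes. The closest earlier work is that of Eteve \cite{Et} on the disjointness of the cohomology groups for roots of the full twist; we prove directly the form that we need. A field automorphism is induced by an endomorphism of infinite order of the algebraic group. We replace it by an algebraic automorphism of finite order through a restriction of scalars, a device used by Digne \cite{Di} for Shintani descent (see also \cite{Co} on base change).

Section \ref{sec:SL2} treats $\PSL_2(p^n)$. We follow Okuyama's sequence of tilts \cite{Ok,Yo}, give a proof of it, and show that it can be carried out equivariantly by working with subfields at the same time. In Section \ref{sec:final} we assemble these results, and derive Theorem \ref{thm:fusion} with the help of the classification of strongly closed subgroups \cite{FF}.

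%=================
\section{Notations and preliminary lemmas}
\label{sec:notations}

Modules are finitely generated and complexes are bounded. We write $X^*$ for the $k$-dual of $X$, $\simeq$ for a homotopy equivalence, and $\Ho(kG)$ for the homotopy category of $kG$-modules, in which idempotents split. Bimodules over group algebras are identified with modules for direct products, and $\Delta U=\{(u,u)\,;\ u\in U\}$. We write $\Br_R$ for the Brauer functor and $\br_R$ for the Brauer map at a $p$-subgroup $R$.

Let $N$ be a subgroup of $G$ that contains a Sylow $p$-subgroup $D$. A splendid Rickard equivalence between a block of $G$ and a block of $N$ is given by a complex $Y$ of relatively $\Delta D$-projective $p$-permutation bimodules, such that $Y\otimes_{N}Y^*$ and $Y^*\otimes_{G}Y$ are homotopy equivalent to the two block algebras. Such equivalences can be composed, and they lift from $k$ to $\ringO$ \cite[Theorem 5.2]{Ri96}. We therefore work over $k$. The first lemma goes back to Bouc \cite{Bouc}.

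\begin{lem}
\label{lem:Bouc}
\begin{enumerate}[(i)]
\item A morphism $M\to M'$ of $p$-permutation $kG$-modules whose Brauer quotients are all surjective is split surjective.
\item Let $X$ be a complex of $p$-permutation $kG$-modules whose Brauer quotients all have cohomology in degree $0$ only. Then $H^0(X)$ is a $p$-permutation module, and $X\simeq H^0(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we may assume that $G$ is a $p$-group. The space $M'^R$ is spanned by the image of $M^R$ and by traces from proper subgroups of $R$. By induction on $|R|$, the map $M^R\to M'^R$ is onto. Since $M'$ is a sum of modules $k[G/R]$, the morphism splits.

In (ii), if the last non-zero term of $X$ has positive degree, then (i) applies to the last differential, and a contractible summand splits off. Brauer functors commute with duality on $p$-permutation modules, so the terms of negative degree are removed in the same way.
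\end{proof}

If a subgroup $U$ of $G$ normalises a subgroup $H$, we denote by $H\rtimes U$ the subgroup $(H\times 1)\Delta U$ of $G\times G$, and we identify $H$ with $H\times 1$. A complex $X$ of $k[H\rtimes U]$-modules is \emph{splendid} if its terms are relatively $\Delta U$-projective $p$-permutation modules. This property is preserved by restriction to $H\rtimes U'$ for $U'\leqslant U$. For a $p$-subgroup $R$ of $U$, we set
\[
X(R)=\Br_{\Delta R}(X).
\]
If $X$ is splendid, this is a complex of projective $kC_H(R)$-modules. For $g\in G$, we denote by ${}^gX$ the conjugate of $X$ by $(g,g)$.

\begin{lem}
\label{lem:BrHom}
Let $X$ and $X'$ be complexes of $k[H\rtimes R]$-modules, where $R$ is a $p$-group and $X$ is splendid. The natural map
\[
\Br_R\bigl(\Hom^\bullet_{kH}(X,X')\bigr)\ \to\ \Hom^\bullet_{kC_H(R)}(X(R),X'(R))
\]
is an isomorphism.
\end{lem}

\begin{proof}
We may assume that $X=k[(H\rtimes R)/\Delta R_1]$, so that $\Hom^\bullet_{kH}(X,X')\cong\Ind_{R_1}^RX'$. Both sides vanish if $R_1<R$, and both are $X'(R)$ if $R_1=R$.
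\end{proof}

%=================
\section{Equivariant equivalences and the Brauer construction}
\label{sec:criterion}

Let $H$ be a normal subgroup of $G$ with an abelian Sylow $p$-subgroup $Q$, and let $D$ be a Sylow $p$-subgroup of $G$ that contains $Q$. We set
\[
N=N_G(Q),\qquad K=N_H(Q),\qquad C=C_H(Q)=Q\times O_{p'}(C).
\]
Then $G=HN$ and $D\leqslant N$. Let $b$ be the principal block of $kH$, and $c$ the principal block of $kC$. The latter is also the principal block of $kK$, and $\br_Q(b)=c$. The group $H\rtimes N$ is the fibre product of $G$ and $N$ over $G/H$, and it contains $H\times K$.

An \emph{equivariant equivalence} for $(G,H)$ is a splendid complex $X=bXc$ of $k[H\rtimes N]$-modules such that
\begin{equation}
\label{eq:def}
X^*\otimes_{kH}X\simeq kKc,\qquad X\otimes_{kK}X^*\simeq kHb,\qquad X(Q)\simeq kCc,
\end{equation}
as complexes of modules for $K\rtimes N$, $H\rtimes G$ and $C\rtimes N$ respectively.

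The terms of a splendid complex $X$ are projective on each side. So $X^*$ is both left and right adjoint to $X$, and the units and counits are equivariant. This has two consequences.

First, an inverse is isomorphic to an adjoint. So the first two conditions of \eqref{eq:def} hold as soon as they hold with some complex $X'=cX'b$ in place of $X^*$.

Second, they hold as soon as the unit $kKc\to X^*\otimes_{kH}X$ is a homotopy equivalence over $K\rtimes N$; this is the argument of \cite[Theorem 2.1]{Ri96}. Indeed, the counit of the other adjunction is the dual map, hence is invertible too. By the triangle identities, the composite $X\otimes_{kK}X^*\to kHb\to X\otimes_{kK}X^*$ is invertible. Thus $X\otimes_{kK}X^*$ is a non-zero summand of the indecomposable object $kHb$.

\begin{lem}
\label{lem:blocks}
Assume that $(G,H)$ has an equivariant equivalence. If $e$ is a block of $kG$ with $eb=e$, then $\br_Q(e)$ is a block of $kN$, and it is splendidly Rickard equivalent to $e$.
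\end{lem}

\begin{proof}
Let $Y=\Ind_{H\rtimes N}^{G\times N}X$. As in \cite{Ma96}, the complexes $Y^*\otimes_{kG}Y$ and $Y\otimes_{kN}Y^*$ are induced from the first two complexes of \eqref{eq:def}. So $Y$ is a splendid Rickard equivalence between $kGb$ and $kNc$, and it matches their blocks bijectively. The complex $\Br_{\Delta Q}(Y)$ has the summand $\Ind_{C\rtimes N}^{C_G(Q)\rtimes N}X(Q)\simeq kC_G(Q)c$. Hence $eYf$ is not contractible when $f$ is a block of $kNc$ with $\br_Q(e)f\neq0$. Since $\br_Q(b)=c$, every $f$ satisfies this condition for some $e$. The bijection is therefore $e\mapsto\br_Q(e)$.
\end{proof}

The next lemma requires an action of $D$ only, and produces the action of $N$.

\begin{lem}
\label{lem:criterion}
Let $X_0$ be a splendid complex of $k[H\rtimes D]$-modules. Assume that
\begin{enumerate}[(a)]
\item $X_0(Q)\simeq kCc$ as complexes of $k[C\rtimes D]$-modules;
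\item whenever $R\leqslant D$, $g\in G$ and ${}^gR\leqslant D$, there is no non-zero morphism ${}^g(X_0(R))\to X_0({}^gR)[i]$ in $\Ho(kC_H({}^gR))$ with $i\neq 0$;
\item the virtual projective character of $H$ defined by $X_0$ has norm $|Q|\,|K:C|$.
\end{enumerate}
Then $(G,H)$ has an equivariant equivalence.
\end{lem}

Here the norm of a virtual character $\chi$ is $\langle\chi,\chi\rangle$.

\begin{proof}
Set $\tilde X=\Ind_{H\rtimes D}^{H\rtimes N}X_0=\bigoplus_{n\in N/D}{}^nX_0$ and $\cE^\bullet=\tilde X^*\otimes_{kH}\tilde X=\End^\bullet_{kH}(\tilde X)$. The terms of $\tilde X$ are summands of permutation modules on sets that map to $(H\rtimes N)/\Delta N=H$. So the terms of $\cE^\bullet$ are summands of permutation modules on $(K\rtimes N)$-sets that map to $H$. A subgroup of the Sylow subgroup $Q\rtimes D$ at which $\cE^\bullet$ has a non-zero Brauer quotient therefore fixes some $h\in H$. It is equal to
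\[
\Delta_hR=\{({}^hu,u)\,;\ u\in R\},\qquad\text{with } R\leqslant D \text{ and } {}^hR\leqslant D.
\]
By Lemma \ref{lem:BrHom}, this Brauer quotient is $\Hom^\bullet_{kC_H(R)}\bigl({}^{h^{-1}}(\tilde X({}^hR)),\tilde X(R)\bigr)$. Now $\tilde X(R)$ is the sum of the complexes ${}^n(X_0(R^n))$, over the cosets $nD$ with $R^n\leqslant D$. By (b), all Brauer quotients of $\cE^\bullet$ have cohomology in degree $0$ only. By Lemma \ref{lem:Bouc}, $\cE^\bullet$ is homotopy equivalent to the $p$-permutation $k[K\rtimes N]$-module $\cE=H^0(\cE^\bullet)$.

The restriction of $\cE$ to $Q\times Q$ is the sum of the permutation modules $\Hom_{\Ho(kH)}({}^nX_0,{}^{n'}X_0)$. By (b), the dimension of such a module is a scalar product of two characters, so it is at most $|Q|\,|K:C|$ by (c). By (a), its Brauer quotient is non-zero at each of the $|K:C|$ subgroups $\Delta_hQ$ with $h\in K$. All point stabilisers have order at most $|Q|$, so these subgroups are the stabilisers of $|K:C|$ distinct orbits of length $|Q|$. There is no room for any other orbit. Thus the restriction of $\cE$ to $Q\times Q$ is a sum of modules $k[(Q\times Q)/\Delta_hQ]$ with $h\in K$.

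The Brauer map $\cE^{\Delta D}\to\cE(Q)^{\Delta D}$ is onto, as one sees on a permutation basis. Since $|N:D|$ is prime to $p$, the map $\cE^{\Delta N}\to\cE(Q)^{\Delta N}$ is onto as well. As $\cE^\bullet\simeq\cE$, this is the algebra morphism
\[
\End_{\Ho(k[H\rtimes N])}(\tilde X)\ \to\ \End_{\Ho(k[C\rtimes N])}(\tilde X(Q)).
\]
By (a), we have $\tilde X(Q)\simeq\Ind_{C\rtimes D}^{C\rtimes N}kCc$, of which $kCc$ is a summand. Lifting the corresponding idempotent gives a summand $X$ of $\tilde X$ with $X(Q)\simeq kCc$. We may replace $X$ by $bXc$.

The complex $X^*\otimes_{kH}X$ is homotopy equivalent to a summand $\cE'$ of $\cE$. The unit $\eta:kKc\to\cE'$ has an invertible Brauer quotient at $\Delta Q$, and hence at each conjugate $\Delta_hQ$ with $h\in K$. Over $Q\times Q$, the source and the target of $\eta$ are sums of the indecomposable modules $k[(Q\times Q)/\Delta_hQ]$. These Brauer quotients are the diagonal blocks of $\eta$, and the other blocks are radical morphisms. So $\eta$ is an isomorphism, and $X$ is an equivariant equivalence.
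\end{proof}

\begin{lem}
\label{lem:coprime}
Assume that $p$ does not divide $|G:H|$, and that there is a splendid Rickard complex $X_0$ for $kHb$ and $kKc$ with ${}^nX_0\simeq X_0$ for all $n\in N$. Then $(G,H)$ has an equivariant equivalence.
\end{lem}

\begin{proof}
Here $D=Q$. By \cite[Theorem 4.1]{Ri96}, $X_0(R)$ is a Rickard complex for the principal blocks of $C_H(R)$ and $C_K(R)$. Since $kCc$ is local, condition (a) holds after a shift. In (b), we have $g\in NC_H(R)$ by Burnside's theorem, so the two complexes are homotopy equivalent, and they are tilting complexes. The norm in (c) is $\dim kKc=|Q|\,|K:C|$.
\end{proof}

%=================
\section{Permuting the simple factors}
\label{sec:wreath}

The $p$-th tensor power of the contractible complex $k\to k$ is not contractible as a complex of $k\mathfrak S_p$-modules. So the ordinary tensor power, which is used in \cite{Ma96}, is not suitable here. We use its derived functor in the sense of Dold and Puppe \cite{DP}.

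\begin{lem}
\label{lem:wreath}
If $(G,H)$ has an equivariant equivalence, then so has $(G\wr\mathfrak S_m,H^m)$ for every $m$.
\end{lem}

\begin{proof}
Let $Z$ be a complex of modules for some group $U$, in non-negative homological degrees. Let $Z_\bullet$ be the simplicial module attached to it by the Dold--Kan correspondence; each $Z_n$ is a direct sum of terms of $Z$. Let $\cT(Z)$ be the normalised complex of the simplicial $k[U\wr\mathfrak S_m]$-module $n\mapsto Z_n^{\otimes m}$. It is bounded, and its terms are summands of the modules $Z_n^{\otimes m}$.

Chain homotopies correspond to simplicial homotopies, and these are preserved by any functor applied degreewise. So $\cT$ preserves homotopy equivalences. The Eilenberg--Zilber equivalence is natural, hence equivariant. Applying it before and after taking the $m$-th power, we get
\[
\cT(Z')\otimes_{kH^m}\cT(Z)\ \simeq\ \cT(Z'\otimes_{kH}Z),
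\]
and likewise for tensor products over $kK$ or over $k$.

Let $X$ be an equivariant equivalence, and choose $r$ such that $\cT$ is defined on $X[r]$ and $X^*[r]$. Set $\Sigma=\cT(k[r])$. For a module $M$, we have $\cT(M[r])=M^{\otimes m}\otimes\Sigma$ and $\cT(M[2r])\simeq M^{\otimes m}\otimes\Sigma\otimes\Sigma$. The complex $\Sigma$ is the reduced chain complex of the $m$-th smash power of a simplicial $r$-sphere. The fixed points of any subgroup of $\mathfrak S_m$ form a sphere, so every Brauer quotient of $\Sigma$ has one-dimensional cohomology. Hence $\Sigma\otimes\Sigma^*\simeq k$ by Lemma \ref{lem:Bouc}.

It follows that $X_m=\cT(X[r])\otimes\Sigma^*$ has the inverse $\cT(X^*[r])\otimes\Sigma^*$. Moreover $X_m(Q^m)=\cT(X(Q)[r])\otimes\Sigma^*\simeq(kCc)^{\otimes m}$.

It remains to see that $X_m$ is splendid. Let $\Omega$ be an $(H\rtimes N)$-set with a set of orbit representatives whose stabilisers lie in $\Delta N$. Every orbit of the wreath product on $\Omega^m$ contains a tuple of such representatives. The stabiliser of that tuple lies in $\Delta N\wr\mathfrak S_m$, as required.
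\end{proof}

\begin{lem}
\label{lem:product}
Let $H$ be a direct product of non-abelian simple groups $S$ such that each pair $(\Aut(S),S)$ has an equivariant equivalence. Then $(G,H)$ has one, for every finite group $G$ in which $H$ is normal.
\end{lem}

\begin{proof}
The group $\Aut(H)$ is a direct product of groups $\Aut(S)\wr\mathfrak S_m$. The tensor product of the complexes of Lemma \ref{lem:wreath} is an equivariant equivalence for $(\Aut(H),H)$. We restrict it along the morphism $G\to\Aut(H)$, which is the identity on $H$. The conditions \eqref{eq:def} are preserved. A permutation module induced from a diagonal subgroup restricts to a sum of such modules, so the complex remains splendid.
\end{proof}

%=================
\section{Comparing Deligne--Lusztig complexes}
\label{sec:DL}

Let $\bG$ be a connected reductive group in positive characteristic different from $p$, with a Steinberg endomorphism $F$. Let $q>1$ be the real number such that $q^{-1}F$ has finite order on $Y(\bT)\otimes\mathbb R$, where $Y(\bT)$ is the cocharacter group of an $F$-stable maximal torus. Suzuki and Ree groups are allowed.

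We fix a root of unity $\zeta=e^{i\theta}$ with $0\leqslant\theta\leqslant\pi$, such that $q\zeta\equiv1$ modulo a prime ideal above $p$ in the ring of algebraic integers. The order of $\bT^F$ is $|\det(F-1)|$ for any $F$-stable torus $\bT$. So $p$ divides this order if $q\zeta$ is an eigenvalue of $F$ on $Y(\bT)$.

A \emph{$\zeta$-pair} $(\bL,x)$ consists of an $F$-stable Levi subgroup $\bL$ such that $[\bL,\bL]^F$ is a $p'$-group, and of a vector $x\in Y(Z^\circ(\bL))\otimes\mathbb C$ such that
\[
Fx=q\zeta x,\qquad \re\alpha(x)\neq0\ \text{ for every root $\alpha$ of $\bG$ that is not a root of $\bL$.}
\]
The roots with $\re\alpha(x)>0$ define the unipotent radical $\bV$ of a parabolic subgroup with Levi complement $\bL$. The group $\bL^F$ has a central Sylow $p$-subgroup; let $c_\bL$ be its principal block. We set
\[
\bY_\bV=\{g\bV\in\bG/\bV\,;\ g^{-1}F(g)\in\bV\cdot F(\bV)\},\qquad X_{\bL,x}=\RG_c(\bY_\bV,k)\,c_\bL.
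\]
This is a perfect complex of $k\bG^F$-modules. All \'etale cohomology is computed over $\mathbb F_p$ and extended to $k$.

\begin{thm}
\label{thm:vanishing}
Let $(\bL,x)$ and $(\bL',y)$ be $\zeta$-pairs with $\dim\bL=\dim\bL'$. Then $\Hom_{D^b(k\bG^F)}(X_{\bL,x},X_{\bL',y}[j])=0$ for all $j\neq0$.
\end{thm}

We first translate the data to the Weyl group. Choose an $F$-stable Borel subgroup $\bB_\bL$ of $\bL$ and an $F$-stable maximal torus $\bT$ in it, and set $\bB=\bB_\bL\bV$. Let $W$ be the Weyl group of $\bT$, with length function $l$, and let $\mathfrak C\subset Y(\bT)\otimes\mathbb R$ be the chamber of $\bB$. Define $w\in W$ by $F(\bB)={}^w\bB$. Then $F=qw\phi$ on $Y(\bT)\otimes\mathbb R$, where $\phi$ has finite order and preserves $\mathfrak C$.

Let $\cB$ be the flag variety, and $O_v$ the $\bG$-orbit of $(\bB,{}^v\bB)$ in $\cB\times\cB$. Then $F(O_v)=O_{\bar v}$, where $\bar v=\phi v\phi^{-1}$. We make the same choices for $\bL'$, and transport them by an element that conjugates $(\bT',\bB')$ to $(\bT,\bB)$. This gives the same $\phi$, and an element $w'$ such that
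\[
w\phi\, x=\zeta x,\qquad w'\phi\, y=\zeta y.
\]
The stabiliser $W_x$ is the Weyl group of $\bL$. An element $\psi$ of $W\phi$ with $\psi x=\zeta x$ lies in $W_xw\phi$, so it describes the action of $q^{-1}F$ on a maximal torus of $\bL$. It has no eigenvalue $\zeta$ on the span of the coroots of $\bL$, because $[\bL,\bL]^F$ is a $p'$-group. Hence
\begin{equation}
\label{eq:minimal}
\text{if $\psi\in W\phi$ and $\psi x=\zeta x$, then $W_x$ fixes every $\zeta$-eigenvector of $\psi$.}
\end{equation}
The same holds for $y$.

The length $l(w)$ is the number of roots such that $\alpha(x)$ is non-zero with argument between $\pi/2-\theta$ and $\pi/2$. Since $F$ permutes the roots up to positive scalars, the family of these arguments, over all roots, is invariant under translation by $\theta$. The number of them in an interval $[t,t+\theta)$ is thus independent of $t$, and equals its mean value $\theta(\dim\bG-\dim\bL)/2\pi$. In particular $l(w)=l(w')$.

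Finally, multiplying $y$ by a complex number close to $1$ does not change $X_{\bL',y}$. So we may assume that, for all roots $\alpha$ and $\beta$,
\begin{equation}
\label{eq:generic}
\alpha(x)\overline{\beta(y)}\ \text{ is zero or is not real.}
\end{equation}

We work in the $\bG$-equivariant derived category of $\cB\times\cB$, and write convolution as a product. Let $\cS_v$ and $\cC_v$ be the extensions of $k_{O_v}[l(v)]$ by zero and by derived direct image. We use the following standard facts (see \cite[\S2]{BBM}; the proofs apply to any coefficient field).
\begin{itemize}
\item If $l(vv')=l(v)+l(v')$, then $\cS_v\cS_{v'}=\cS_{vv'}$ and $\cC_v\cC_{v'}=\cC_{vv'}$. The object $\cS_v$ is invertible, with inverse $\cC_{v^{-1}}$.
\item For a simple reflection $s$, the cone of $\cS_s\to\cC_s$ is an extension of shifts of the unit $\cS_1$.
\item The stalks of an object $\cK$ along $O_v$ lie in degrees $\leqslant-l(v)$ if and only if $\Hom(\cK,\cC_v[j])=0$ for all $j<0$. If these stalks are zero, then all the groups $\Hom(\cK,\cC_v[j])$ are zero.
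\end{itemize}
By the first two facts, $\cS_s\cS_v$ is an iterated extension of $\cS_{sv}$ and, only if $sv<v$, of shifts of $\cS_v$. Similarly, $\cS_v\cC_s$ is an iterated extension of $\cS_{vs}$ and, only if $vs>v$, of shifts of $\cS_v$.

For $v\in W$ and a root $\alpha$, we write $v\to s_\alpha v$ if $\alpha(x)$ and $\alpha(vy)$ are not both zero and $\im\bigl(\alpha(x)\overline{\alpha(vy)}\bigr)\leqslant0$.

\begin{lem}
\label{lem:folding}
The object $\cS_{w^{-1}}\cS_v\,\cC_{w'}$ is an iterated extension of $\cS_{w^{-1}vw'}$ and of shifts of objects $\cS_{w^{-1}v'w'}$, where $v'$ is the end of a non-empty chain $v\to\cdots\to v'$.
\end{lem}

\begin{proof}
For all but finitely many $t\in[0,\theta]$, there is a chamber on which a root $\alpha$ has the sign of $\re\alpha(e^{it}x)$ if $\alpha(x)\neq0$, and its sign on $\mathfrak C$ if $\alpha(x)=0$. This chamber is $\mathfrak C$ for $t=0$ and $w\mathfrak C$ for $t=\theta$. At each exceptional time $t$, we join the chambers before and after $t$ by a minimal gallery. It crosses the walls with $\alpha(x)\neq0=\re\alpha(e^{it}x)$, and the closures of its chambers contain $\re(e^{it}x)$. As $\theta\leqslant\pi$, no wall is crossed twice in all, so we obtain a reduced expression of $w$. The vector $y$ gives in the same way a reduced expression of $w'$.

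We multiply $\cS_v$ on the left by the factors of $\cS_{w^{-1}}$, and on the right by those of $\cC_{w'}$, in chronological order. Suppose that the two galleries have reached $a\mathfrak C$ and $a'\mathfrak C$, and that the next step takes place at time $t$. Consider its effect on an object $\cS_{a^{-1}ua'}$.

If the step is from $a$ to $as$, set $\alpha=a\alpha_s$, where $\alpha_s$ is the simple root of $s$. The real part of $\alpha(e^{it}x)$ passes from positive to negative values, so $\alpha(e^{it}x)=i\rho$ with $\rho>0$. We obtain $\cS_{(as)^{-1}ua'}$, and possibly shifts of $\cS_{(as)^{-1}s_\alpha ua'}$. The latter occur only if $\alpha$ is negative on $ua'\mathfrak C$, and then
\[
\im\bigl(\alpha(x)\overline{\alpha(uy)}\bigr)=\rho\,\re\alpha(e^{it}uy)\leqslant0.
\]

If the step is from $a'$ to $a's$, set $\alpha=ua'\alpha_s$, so that $\alpha(e^{it}uy)=i\rho$ with $\rho>0$. We obtain $\cS_{a^{-1}ua's}$, and possibly shifts of $\cS_{a^{-1}s_\alpha ua's}$. The latter occur only if $\alpha$ is positive on $a\mathfrak C$, and then
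\[
\im\bigl(\alpha(x)\overline{\alpha(uy)}\bigr)=-\rho\,\re\alpha(e^{it}x)\leqslant0.
\]
In both cases the additional terms correspond to an arrow $u\to s_\alpha u$.
\end{proof}

\begin{lem}
\label{lem:diagonal}
For every $v\in W$, the stalks of $\cS_v\,\cC_{w'}\cS_{\bar v^{-1}}$ along $O_w$ lie in degrees $\leqslant-l(w)$.
\end{lem}

\begin{proof}
We have $\Hom(\cS_v\cC_{w'}\cS_{\bar v^{-1}},\cC_w[j])=\Hom(\cS_{w^{-1}}\cS_v\cC_{w'},\cC_{\bar v}[j])$. By Lemma \ref{lem:folding}, it is enough to show that no non-empty chain leads from $v$ to
\[
v'=w\bar vw'^{-1}=(w\phi)\,v\,(w'\phi)^{-1}.
\]
Choose a Euclidean product invariant under $W$ and $\phi$, and extend it to a Hermitian product that is linear in the first variable. Set $\omega(u)=\im\langle x,uy\rangle$. Then
\[
\omega(s_\alpha u)=\omega(u)-\tfrac12\langle\alpha^\vee,\alpha^\vee\rangle\,\im\bigl(\alpha(x)\overline{\alpha(uy)}\bigr),
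\]
so $\omega$ does not decrease along a chain. The isometry $\zeta^{-1}w\phi$ fixes $x$ and sends $vy$ to $v'y$, so $\omega(v')=\omega(v)$.

Suppose that a non-empty chain exists. Then $\omega$ is constant along it. By \eqref{eq:generic}, at each step $u\to s_\alpha u$, exactly one of $\alpha(x)$ and $\alpha(uy)$ is zero. So $s_\alpha$ lies in $W_x$ or fixes $uy$, and therefore $v'y=zvy$ for some $z\in W_x$. Now $x$ and $vy$ are both $\zeta$-eigenvectors of $z^{-1}w\phi$. By \eqref{eq:minimal}, applied to $x$ and to $y$, they have the same stabiliser in $W$. This contradicts the description of the first step of the chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Set $l=l(w)=l(w')$. Let $\bU$ be the unipotent radical of $\bB$, of dimension $d$, and let $\gamma:\cB\to\cB\times\cB$ be the graph of $F$. Set $\mathbf X'=\gamma^{-1}(O_{w'})$, a smooth variety of dimension $l$. Since the Lang map is \'etale, $\gamma$ is transverse to the $\bG$-orbits. Hence $\RG(\cB,\gamma^*\cC_{w'})=\RG(\mathbf X')[l]$. We claim that
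\[
M=\RG_c(\bY_\bU)[l]\otimes^L_{k\bG^F}\RG(\mathbf X')[l]
\]
has no cohomology in positive degrees.

Let $\mathbf Z$ be the variety of triples $(g,a_1,a_2)\in\bG\times\bU\times F(\bU)$ with $g^{-1}F(g)=a_1^{-1}a_2$. It maps onto $\bY_\bU$ by a composite of torsors under connected unipotent groups, of total dimension $2d-l$. The group $\bG^F$ acts freely on $\mathbf Z\times\cB$, and the map $(g,a_1,a_2,\beta)\mapsto(a_1,a_2,g^{-1}\beta)$ identifies the quotient with $\bU\times F(\bU)\times\cB$. By equivariance, $\gamma^*\cC_{w'}$ descends to $f^*\cC_{w'}$, where $f(a_1,a_2,\beta)=(a_1\beta,a_2F(\beta))$. Thus
\[
M[l-4d]\ \cong\ \RG_c(\bU\times F(\bU)\times\cB,\ f^*\cC_{w'}).
\]
We stratify $\cB$ by the Schubert cells $\cB_v=\bU\cdot{}^v\bB$. The map $f$ sends $\bU\times F(\bU)\times\cB_v$ onto $\cB_v\times F(\cB_v)$, by a composite of fibrations in affine spaces of total dimension $2d-l(v)$. So this stratum contributes
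\[
\RG_c(\cB_v\times F(\cB_v),\cC_{w'})[2l(v)-4d]\ =\ (\cS_v\,\cC_{w'}\cS_{\bar v^{-1}})_{(\bB,F(\bB))}[-4d].
\]
The claim follows from Lemma \ref{lem:diagonal}.

By Poincar\'e duality, we get $\Hom(\RG_c(\bY_\bU),\RG_c(\mathbf X')[j])=0$ for $j<0$. We now use the transitivity of Deligne--Lusztig induction. The module $k\bL^Fc_\bL$ is a summand of $k[\bL^F/(\bU\cap\bL)^F]$, so $X_{\bL,x}$ is a summand of $\RG_c(\bY_\bU)$. The trivial module is a summand of $k[\bL'^F/\bB_{\bL'}^F]$, and it is the only composition factor of $k\bL'^Fc_{\bL'}$. So $X_{\bL',y}$ is an iterated extension of summands of $\RG_c(\mathbf X')$.

This proves the theorem for $j<0$. For perfect complexes $X$ and $X'$ over a group algebra, $\Hom(X,X'[j])$ is dual to $\Hom(X',X[-j])$. The case $j>0$ follows by exchanging the two pairs.
\end{proof}

%=================
\section{Lifting field automorphisms}
\label{sec:field}

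\begin{thm}
\label{thm:cross}
Let $p\geqslant5$, and let $S$ be a simple group of Lie type in characteristic different from $p$, with a non-trivial abelian Sylow $p$-subgroup. Then $(\Aut(S),S)$ has an equivariant equivalence.
\end{thm}

We write $S=\bG_0^{F_0}/Z$, where $\bG_0$ is simple and simply connected, and $Z=Z(\bG_0)^{F_0}$. The groups $\PSL_n(r)$ with $p\mid(n,r-1)$, $\PSU_n(r)$ with $p\mid(n,r+1)$, and $E_8(r)$ with $p=5$ have non-abelian Sylow $p$-subgroups. So $p$ is good for $\bG_0$ and does not divide $|Z|$.

We use the description of $\Aut(S)$ in \cite[\S2.5]{GLS}. Among the automorphisms of the abstract group $\bG_0$ that are generated by the standard field and graph endomorphisms, let $\Psi$ be the group of those that commute with $F_0$. Then $\Aut(S)=(\bG_{0,\mathrm{ad}}^{F_0}\Psi)/\langle F_0\rangle$. Let $m$ be the $p$-part of $|\Out(S)|$. Since $p$ is prime to $6|Z|$, there is a Steinberg endomorphism $\sigma$, central in $\Psi$, such that $\sigma^m=F_0$. Its image generates a Sylow $p$-subgroup of $\Out(S)$.

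Let $Q$ be a $\sigma$-stable Sylow $p$-subgroup of $\bG_0^{F_0}$, which we identify with its image in $S$. Since $\bG_0$ is simply connected and $p$ is good, the centraliser in $\bG_0$ of any subgroup of $Q$ is connected and is a Levi subgroup (see \cite[Chapter 13]{CE}). Set $\bL_0=C_{\bG_0}(Q)$. The group $Z(\bL_0)/Z^\circ(\bL_0)$ is a quotient of $Z(\bG_0)$, so its $F_0$-fixed points form a $p'$-group. Hence $Q\leqslant Z^\circ(\bL_0)$, and $[\bL_0,\bL_0]^{F_0}$ is a $p'$-group.

Let $q$ be the real number attached to $\sigma$ as in Section \ref{sec:DL}. Choose a prime ideal $\mathfrak P$ above $p$, and let $\zeta$ be the root of unity of order prime to $p$ with $q\zeta\equiv1$ modulo $\mathfrak P$. Replacing $\mathfrak P$ by its complex conjugate if necessary, we have $\im\zeta\geqslant0$.

\begin{lem}
\label{lem:eigen}
There is a $\zeta$-pair of the form $(\bL_0,x_0)$ for $(\bG_0,\sigma)$.
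\end{lem}

\begin{proof}
Let $\bT$ be a $\sigma$-stable maximal torus of $\bL_0$, and let $u$ be the $p$-part of the automorphism $q^{-1}\sigma$ of $Y(\bT)\otimes\mathbb R$. As $p\geqslant5$, it lies in the Weyl group. It normalises $\bL_0$ and commutes with $F_0$, so it defines an element of the $p'$-group $N_{\bG_0}(\bL_0)^{F_0}/\bL_0^{F_0}$. Hence $u$ acts trivially on $Y(Z^\circ(\bL_0))$. It follows that $q\zeta$ is the only possible eigenvalue of $\sigma$ on $Y(Z^\circ(\bL_0))$ that is congruent to $1$ modulo $\mathfrak P$.

Let $\bT_1$ be the smallest subtorus of $Z^\circ(\bL_0)$ such that $Y(\bT_1)\otimes\mathbb C$ contains the corresponding eigenspace. It is $\sigma$-stable. Since $m$ is a power of $p$, the determinant of $\sigma^m-1$ on $Y(Z^\circ(\bL_0)/\bT_1)$ is prime to $p$. So $Q\leqslant\bT_1$. A root that vanishes on the eigenspace is trivial on $\bT_1$, hence is a root of $\bL_0$. We may thus take for $x_0$ a general vector of the eigenspace.
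\end{proof}

We now set
\[
\bG=\bG_0^m,\qquad \bL=\bL_0^m,\qquad x=(x_0,\dots,x_0),\qquad F=\tau\sigma,
\]
where $\tau$ permutes the factors cyclically and $\sigma$ acts on each of them. Projection on a factor identifies $\bG^F$ with $\bG_0^{F_0}$, and $\tau$ acts on this group as $\sigma^{-1}$. So $D=Q\langle\tau\rangle$ is a finite group of algebraic automorphisms of $\bG$, and it maps isomorphically onto a Sylow $p$-subgroup of $\Aut(S)$. The pair $(\bL,x)$ is a $\zeta$-pair for $(\bG,F)$, and it is fixed by $D$.

Let $R\leqslant D$. The group $C_\bG(R\cap Q)$ is a product of $m$ connected reductive groups, which the cyclic group $R/(R\cap Q)$ permutes freely. So the fixed point group $\bG^R$ is connected and reductive. In the same way, $\bL^R$ is isomorphic to a product of $m/|R:R\cap Q|$ copies of $\bL_0$. It is the centraliser in $\bG^R$ of the diagonal copy of $Z^\circ(\bL_0)$. Thus $(\bL^R,x)$ is a $\zeta$-pair for $(\bG^R,F)$, with unipotent radical $\bV^R$.

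\begin{proof}[Proof of Theorem \ref{thm:cross}]
The finite group $(\bG^F\times\bL^F)\Delta\langle\tau\rangle$ acts on $\bY_\bV$. By \cite{Ri94}, the complex $\RG_c(\bY_\bV,k)$ is represented by a complex whose terms are summands of sums of permutation modules on orbits of points. The Brauer quotient of this complex at a $p$-subgroup is homotopy equivalent to the analogous complex for the variety of fixed points, compatibly with the action of the normaliser. We multiply this complex by $c_\bL$. The group $Z$ then acts trivially, and we get a complex $X_0$ of $k[S\rtimes D]$-modules.

We recall two facts from \cite[\S3.A]{BDR}, applied to the disconnected group $\bG\langle\tau\rangle$. The first is that, for $R\leqslant D$, the variety $(\bY_\bV)^{\Delta R}$ is the Deligne--Lusztig variety $\bY_{\bV^R}$ of $\bG^R$. The second is that a $p$-subgroup of $\bG^F\rtimes D$ that fixes a point $g\bV$ is $\bG^F$-conjugate to some $\Delta R$. Indeed, by coprimality one can choose $g$ so that the subgroup is $\{({}^gu,u)\,;\ u\in R\}$; then $g^{-1}F(g)\in\bG^R$, and Lang's theorem gives $g\in\bG^F\bG^R$. So $X_0$ is splendid and, since $\br_R(c_\bL)=c_{\bL^R}$,
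\begin{equation}
\label{eq:local}
X_0(R)\ \cong\ X_{\bL^R,x}\qquad\text{in } D^b(k(\bG^R)^F).
\end{equation}
Note that $C_S(R)$ is the quotient of $(\bG^R)^F$ by a central $p'$-subgroup. We check the conditions of Lemma \ref{lem:criterion}.

Condition (a) holds because $\bG^Q=\bL$, so that $(\bY_\bV)^{\Delta Q}=\bL^F$.

For (b), let $\mathcal A$ be the group of abstract automorphisms of $\bG$ generated by $\bG_{\mathrm{ad}}^F$, $\Psi$ and $\tau$. It maps onto $\Aut(S)$, with central infinite cyclic kernel $\langle F\rangle$. Let $g\in\Aut(S)$ satisfy ${}^gR\leqslant D$. We may lift $g$ to an element $\tilde g$ of $\mathcal A$ that is a bijective morphism of algebraic groups. Two elements of finite order of $\mathcal A$ with the same image in $\Aut(S)$ are equal. So $\tilde gR\tilde g^{-1}={}^gR$ inside $\mathcal A$.

Thus $\tilde g$ restricts to a bijective morphism $\bG^R\to\bG^{{}^gR}$ that commutes with $F$. It takes $(\bL^R,x)$ to a $\zeta$-pair $(\bL',y)$, and induces a universal homeomorphism between the two Deligne--Lusztig varieties. Hence ${}^g(X_0(R))\cong X_{\bL',y}$. The dimension of $\bL^R$ depends only on the index $|R:R\cap S|$, so $\dim\bL'=\dim\bL^{{}^gR}$. Condition (b) now follows from \eqref{eq:local} and Theorem \ref{thm:vanishing}.

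For (c), the character of $X_0$ is $R_\bL^\bG(\rho)$, where $\rho$ is $|Q|$ times the characteristic function of the $p$-regular elements of $\bL^F$. The function $\rho$ depends only on semisimple parts, so it is a linear combination of characters $R_\bT^\bL(\eta)$. Every $F$-stable maximal torus of $\bL$ has $Q$ as the Sylow $p$-subgroup of its group of rational points. So an element of $\bG^F$ that conjugates one such torus to another normalises $Q$. The orthogonality relations \cite[Theorem 6.8]{DL} then give
\[
\langle R_\bL^\bG\rho,R_\bL^\bG\rho\rangle=\sum_{n\in N_{\bG^F}(Q)/\bL^F}\langle\rho,{}^n\rho\rangle=|K:C|\,|Q|.\qedhere
\]
\end{proof}

%=================
\section{The defining characteristic}
\label{sec:SL2}

\begin{thm}
\label{thm:SL2}
Let $S=\PSL_2(q)$, where $q$ is a power of $p\geqslant5$. Then $(\Aut(S),S)$ has an equivariant equivalence.
\end{thm}

Here $C=Q$ is the upper unitriangular group, and $K=QT$ with $T$ the diagonal torus. We identify the characters of $T$ with the even residues $\mu$ modulo $q-1$. Let $k_\mu$ be the simple $kK$-module of weight $\mu$, let $f_\mu\in kT$ be its idempotent, and let $\Pi_\mu=kKf_\mu$ be its projective cover. We recall some classical facts (see \cite{Bo}).

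The simple $kSb$-modules are the modules $V_\mu=\bigotimes_a(\mathrm{Sym}^{\mu_a}k^2)^{(p^a)}$, where $\mu=\sum_a\mu_ap^a$ is written in base $p$ and $0\leqslant\mu<q-1$. Over $K$, the module $V_\mu$ has socle $k_\mu$, spanned by the highest weight vector. The only other block contains the Steinberg module $\mathrm{St}$, whose restriction to $K$ is $\Pi_0$. The Bruhat decomposition gives an isomorphism of $kK$-bimodules
\begin{equation}
\label{eq:Bruhat}
kSb\ \cong\ kK\oplus\bigoplus_{\mu\neq0}\Pi_{-\mu}\otimes\Pi_\mu^*.
\end{equation}
For $\mu\neq0$, the module $W_\mu=\Ind_K^Sk_\mu$ is not simple, and has head $V_\mu$ and socle $V_{-\mu}$. Up to scalars, the only non-zero non-invertible morphisms between these modules are the composites $W_\mu\to V_\mu\to W_{-\mu}$.

Let $h(\mu)$ be the least distance to $\mathbb Z$ of a number $p^a\mu/(q-1)$ with $a\geqslant0$. We call $\mu\neq0$ \emph{small} if $p^a\mu/(q-1)\equiv h(\mu)$ modulo $\mathbb Z$ for some $a$, and \emph{large} if $-\mu$ is small. Every non-zero $\mu$ is small or large, possibly both. For $t>0$, we set
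\[
\Lambda_t=\{\mu\,;\ h(\mu)\geqslant t\},\qquad I_t=\{\lambda\text{ large}\,;\ h(\lambda)=t\}.
\]
The set $I_t$ is empty or is one orbit under multiplication by $p$.

\begin{lem}
\label{lem:weights}
\begin{enumerate}[(i)]
\item If $\nu$ is small, the weights of $V_\nu$, counted with multiplicity, are $\nu$, $-\nu$ and characters $\mu$ with $h(\mu)<h(\nu)$.
\item If $\lambda$ is large and $h(\mu)\geqslant h(\lambda)$, then $[W_\mu:V_\lambda]=\delta_{\mu,\lambda}+\delta_{\mu,-\lambda}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), a Frobenius twist reduces us to the case $\nu=(q-1)h(\nu)$. The weights other than the two extreme ones are then integers of absolute value less than $\nu$.

For (ii), multiplication of polynomials maps $V_{-\lambda}\otimes V_\lambda$ onto the projective module $\mathrm{St}$. As $V_{-\lambda}$ is self-dual, the projective module $\mathrm{St}\otimes V_{-\lambda}$ maps onto $V_\lambda$. So $[W_\mu:V_\lambda]$ is at most $\dim\Hom_{kS}(\mathrm{St}\otimes V_{-\lambda},W_\mu)$, which is the multiplicity of the weight $\mu$ in $V_{-\lambda}$. By (i), this is $\delta_{\mu,\lambda}+\delta_{\mu,-\lambda}$. The head and the socle of $W_\mu$ give the opposite inequality.
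\end{proof}

Let $X$ be a complex of $(kSb,kK)$-bimodules with terms projective on each side, endowed with a morphism $kSb\to X$. Set $A=\End_{\Ho(kS)}(X)^{\mathrm{op}}$; this algebra receives a morphism from $kK$. We say that $X$ has \emph{level $t$} if the following conditions hold.
\begin{enumerate}[(L1)]
\item We have $\Hom_{\Ho(kS)}(X,X[j])=0$ for $j\neq0$, and
$A\cong kK\oplus\bigoplus_{\mu\in\Lambda_t}\Pi_{-\mu}\otimes\Pi_\mu^*$ as $kK$-bimodules.
\item For $\mu\in\Lambda_t$ and every subquotient $M$ of $W_\mu$, the induced maps $W_\mu\to X\otimes_{kK}k_\mu$ and $\Hom^\bullet_{kS}(X,M)\to M$ are quasi-isomorphisms.
\end{enumerate}
By \eqref{eq:Bruhat}, the bimodule $kSb$ has level $t$ when $t$ is the least positive value of $h$.

Assume that $X$ has level $t$. The algebra $A$ is symmetric by (L1), so $A\otimes_{kK}-$ is both left and right adjoint to restriction. For $\nu\notin\Lambda_t$, the $A$-module $A\otimes_{kK}k_\nu$ is the unique extension of $k_\nu$, and we still denote it by $k_\nu$. For $\mu\in\Lambda_t$, condition (L2) turns each subquotient of $W_\mu$ functorially into an $A$-module, and identifies $W_\mu$ with $A\otimes_{kK}k_\mu$.

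\begin{lem}
\label{lem:simples}
The simple $A$-modules are the $k_\nu$ with $\nu\notin\Lambda_t$ and the $V_\mu$ with $\mu\in\Lambda_t$. For $\mu\in\Lambda_t$, the $A$-module $W_\mu$ has head $V_\mu$ and socle $V_{-\mu}$. For $\lambda\in I_t$, its composition factor $V_\lambda$ has multiplicity $\delta_{\mu,\lambda}+\delta_{\mu,-\lambda}$.
\end{lem}

\begin{proof}
By adjunction, a simple $A$-module is a quotient of some $A\otimes k_\mu$ and a submodule of some $A\otimes k_{\mu'}$. If it is none of the $k_\nu$, it is therefore the image of a non-invertible $A$-linear map $W_\mu\to W_{\mu'}$ with $\mu,\mu'\in\Lambda_t$. The $A$-linear maps are the same as the $kS$-linear ones, since both spaces identify with $\Hom_{kK}(k_\mu,W_{\mu'})$. So the simple module is $V_\mu$, and $\mu'=-\mu$. By adjunction again, no $k_\nu$ with $\nu\notin\Lambda_t$ is a quotient or a submodule of $W_\mu$. The first two assertions follow.

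Let $V_\nu$ be a composition factor of the $kS$-module $W_\mu$ with $\nu\notin\Lambda_t$. By Lemma \ref{lem:weights}, $\nu$ is not large, and hence $V_\nu$ has no weight in $\Lambda_t$. So the $A$-module $V_\nu$ has no composition factor $V_\lambda$. The multiplicity of $V_\lambda$ in $W_\mu$ is thus the same over $A$ as over $kS$.
\end{proof}

The next lemma is a form of Okuyama's induction step.

\begin{lem}
\label{lem:step}
Let $X$ have level $t$, and let $t'>t$ be such that $\Lambda_{t'}=\{\mu\,;\ h(\mu)>t\}$. For each $\lambda\in I_t$, let $i_\lambda\in f_\lambda Af_\lambda$ be a primitive idempotent that fixes the highest weight vector of $V_\lambda$. Let $Xi_\lambda$ be the corresponding summand of $Xf_\lambda$. Then the cone $X'$ of the multiplication map
\[
\bigoplus_{\lambda\in I_t}Xi_\lambda\otimes f_\lambda kK\ \to\ X
\]
has level $t'$.
\end{lem}

\begin{proof}
If $\mu\in\Lambda_{t'}$ and $\lambda\in I_t$, then $f_\lambda k_\mu=0$, and $i_\lambda W_\mu=0$ by Lemma \ref{lem:simples}. This gives (L2).

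By Lemma \ref{lem:simples} and adjunction, the restriction of $Ai_\lambda$ to $K$ is $\Pi_\lambda\oplus\Pi_{-\lambda}$. That of $W_\lambda$ is $k_\lambda\oplus\Pi_{-\lambda}$. The map $Ai_\lambda\to W_\lambda$, $a\mapsto a\otimes1$, is onto by the choice of $i_\lambda$. So its kernel $M_\lambda$ restricts to the radical of $\Pi_\lambda$, of dimension $q-1$.

The module $W_{-\lambda}$ has socle $V_\lambda$, so it embeds in $Ai_\lambda$. The composite $W_{-\lambda}\to Ai_\lambda\to W_\lambda$ is non-zero because $\dim W_{-\lambda}>\dim M_\lambda$. It is not invertible because $Ai_\lambda$ is indecomposable. Its image is thus $V_{-\lambda}$. Setting $M'=M_\lambda/(M_\lambda\cap W_{-\lambda})$, we obtain
\[
[Ai_\lambda]=[W_\lambda]+[W_{-\lambda}]-[V_{-\lambda}]+[M']
\]
in the Grothendieck group of $A$. On restriction to $K$, this gives $[M']=[V_{-\lambda}]-[k_\lambda]-[k_{-\lambda}]$. By Lemma \ref{lem:weights} (i), $M'$ has no weight in $\Lambda_t$, so it has no composition factor $V_\mu$ with $\mu\in\Lambda_t$. Therefore
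\begin{equation}
\label{eq:Cartan}
\dim i_{\lambda'}Ai_\lambda=2\delta_{\lambda',\lambda}+\delta_{\lambda',-\lambda}\qquad(\lambda,\lambda'\in I_t).
\end{equation}

By (L1) for $X$, the cohomology of $\End^\bullet_{kS}(X')$ is that of the following complex of $kK$-bimodules, in degrees $-1$, $0$ and $1$:
\[
\bigoplus_\lambda Ai_\lambda\otimes\Pi_\lambda^*
\ \xrightarrow{\ \partial\ }\
A\oplus\bigoplus_{\lambda,\lambda'}\Pi_{\lambda'}\otimes i_{\lambda'}Ai_\lambda\otimes\Pi_\lambda^*
\ \longrightarrow\
\bigoplus_\lambda\Pi_\lambda\otimes i_\lambda A.
\]
Up to signs, the second map is dual to $\partial$. We show that $\partial$ is injective. As the terms are projective right $kK$-modules, it is enough to do so after tensoring with each $k_\lambda$.

The kernel of $\partial\otimes k_\lambda$ is a $kK$-submodule of $M_\lambda$ that is killed by $i_\lambda$. If it is non-zero, it contains a vector $a$ that spans the socle $k_\lambda$ of the $kK$-module $M_\lambda$. There is then a non-zero $A$-linear map $W_\lambda\to M_\lambda$ with $1\otimes1\mapsto a$. This map kills the generator $i_\lambda\otimes1$, which is absurd.

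So the complex has cohomology in degree $0$ only. Its outer terms are projective bimodules, so they split off from the middle term. Their sum is
\[
\bigoplus_{\lambda\in I_t}\Bigl((\Pi_\lambda\otimes\Pi_\lambda^*)^2\oplus(\Pi_{-\lambda}\otimes\Pi_\lambda^*)\oplus(\Pi_\lambda\otimes\Pi_{-\lambda}^*)\Bigr).
\]
The sets $I_t$ and $-I_t$ are equal or disjoint. In both cases, \eqref{eq:Cartan} shows that the cohomology is obtained from $A$ by removing one summand $\Pi_{-\mu}\otimes\Pi_\mu^*$ for each $\mu\in I_t\cup-I_t$. This is (L1) for $X'$.
\end{proof}

We now bring in the automorphisms. We have $N=Q\Omega$, where $\Omega$ is generated by the diagonal torus of $\mathrm{PGL}_2(q)$ and the Galois group of $\mathbb F_q$. Let $\Phi$ be the Sylow $p$-subgroup of this Galois group, so that $D=Q\Phi$. The problem is to choose the idempotents $i_\lambda$ equivariantly. Since $p$ may divide $|\Omega|$, a fixed idempotent of $A/J(A)$ has no formal reason to lift to a fixed idempotent of $A$.

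Let $R\leqslant\Phi$ have order $m$, and write $q=q_R^m$. Then $C_S(R)=\PSL_2(q_R)$. The $R$-fixed characters of $T$ are the residues $\mu=\mu'(q-1)/(q_R-1)$ with $\mu'$ even, and the restriction $\mu_R$ of $\mu$ to $C_T(R)$ is $m\mu'$. So $\mu\mapsto\mu_R$ is a bijection onto the characters of $C_T(R)$, and it preserves $h$ and largeness.

For such a $\mu$, the restriction of $V_\mu$ to $C_S(R)$ is $V_{\mu'}^{\otimes m}$, and $R$ permutes the factors cyclically. Thus $V_\mu$ has an $R$-stable basis of monomials, and its Brauer quotient is the twist of $V_{\mu'}$ by the $m$-th power map:
\begin{equation}
\label{eq:BrV}
V_\mu(R)\cong V_{\mu_R}.
\end{equation}
The highest weight vectors correspond under this isomorphism.

\begin{proof}[Proof of Theorem \ref{thm:SL2}]
Let $t$ run in increasing order through the positive values of $h$, followed by the value $1$. For each $t$, we construct a splendid complex $X$ of $k[S\rtimes N]$-modules that contains $kSb$ as a subcomplex, such that
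\begin{itemize}
\item the terms of $X/kSb$ are projective $k[S\times K]$-modules;
\item for every $R\leqslant\Phi$, the complex $X(R)$ has level $t$ for the group $\PSL_2(q_R)$.
\end{itemize}
We start with $X=kSb$. Suppose that $X$ has been constructed for some $t$.

We first show that $\End^\bullet_{kS}(X)$ is homotopy equivalent to its cohomology $A$ over $K\rtimes N$. Let $U$ be a subgroup of the Sylow subgroup $(Q\times Q)\Delta\Phi$. Apart from the bimodule $kSb$ in degree $0$, the terms of $\End^\bullet_{kS}(X)$ are projective over $Q\times Q$. So the Brauer quotient at $U$ lies in degree $0$ if $U$ meets $Q\times Q$ non-trivially. Otherwise, $U$ is conjugate to $\Delta R$ for some $R\leqslant\Phi$, because $Q$ is a free $\mathbb F_p\Phi$-module. The Brauer quotient at $\Delta R$ is $\End^\bullet_{kC_S(R)}(X(R))$, to which (L1) applies. The assertion follows from Lemma \ref{lem:Bouc}. In particular, $A$ is a $p$-permutation $k\Omega$-module, and $\Br_R(A)$ is the algebra $A_R$ attached to $X(R)$.

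Suppose that $t<1$. By Lemma \ref{lem:simples}, the semisimple quotient of $A$ is given by the $\Omega$-equivariant map
\[
\pi:A\ \to\ \bar A=\prod_{\nu\notin\Lambda_t}\End_k(k_\nu)\times\prod_{\mu\in\Lambda_t}\End_k(V_\mu),
\]
and $\bar A$ is a $p$-permutation $k\Omega$-module. We claim that $\Br_R(\pi)$ is the corresponding map for $A_R$, for each $R\leqslant\Phi$.

Only the $R$-fixed factors contribute to $\Br_R(\bar A)$. For $\nu\notin\Lambda_t$, we obtain an extension of $k_{\nu_R}$ to $A_R$, and there is only one. For $\mu\in\Lambda_t$, the Brauer quotients of the map $\Hom^\bullet_{kS}(X,V_\mu)\to V_\mu$ at the subgroups of $R$ are quasi-isomorphisms, by Lemma \ref{lem:BrHom}, \eqref{eq:BrV} and (L2). So this map is a homotopy equivalence of complexes of $kR$-modules. Thus the $R$-fixed elements of $V_\mu$, like those of $A$, are represented by $R$-equivariant chain maps. The action of $A$ is given by composition, which the Brauer functor preserves. This proves the claim.

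By Lemma \ref{lem:simples} for the subfields, all the maps $\Br_R(\pi)$ are onto. By Lemma \ref{lem:Bouc}, $\pi$ splits as a morphism of $k\Omega$-modules. Choose $\lambda\in I_t$, and let $\Omega_\lambda$ be its stabiliser. The projection of $V_\lambda$ on its highest weight line, along the other monomials, is a primitive idempotent of $\bar A$ fixed by $\Omega_\lambda$. As $\pi$ is onto on fixed points and has nilpotent kernel, it lifts to a primitive idempotent $i_\lambda$ of $A$ fixed by $\Omega_\lambda$. This idempotent commutes with $T$, so it lies in $f_\lambda Af_\lambda$. By conjugation, we define $i_{\lambda'}$ for every $\lambda'\in I_t$.

We have $A^{\Omega_\lambda}=\End_{\Ho(k[S\rtimes\Omega_\lambda])}(X)^{\mathrm{op}}$. So $i_\lambda$ defines a summand $Xi_\lambda$ of $X$ over $S\rtimes\Omega_\lambda$, which is splendid. Let $X'$ be the cone of the adjoint map
\[
\Ind_{S\rtimes\Omega_\lambda}^{S\rtimes N}Xi_\lambda\ =\ \bigoplus_{\lambda'\in I_t}Xi_{\lambda'}\otimes f_{\lambda'}kK\ \to\ X.
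\]
It is splendid, and its new terms are projective over $S\times K$. The complex $X'(R)$ is obtained from $X(R)$ by the construction of Lemma \ref{lem:step}, using the idempotents $\br_R(i_{\lambda'})$ for the $R$-fixed elements $\lambda'$ of $I_t$. By the claim, these idempotents satisfy the assumptions of that lemma. So $X'(R)$ has the next level, and the induction step is complete.

For $t=1$ the set $\Lambda_t$ is empty, so $A\cong kK$ as a bimodule. The unit $kK\to A$ becomes split injective after tensoring with the invertible bimodule $A$. It is therefore an isomorphism. Since $X(Q)=\Br_Q(kSb)=kQ$, the complex $X$ is an equivariant equivalence.
\end{proof}

%=================
\section{Obtaining a splendid equivalence}
\label{sec:final}

From now on, $p\geqslant5$.

\begin{lem}
\label{lem:simple}
Let $S$ be a non-abelian simple group with a non-trivial abelian Sylow $p$-subgroup. If $p\leqslant11$, assume that $S$ is not a sporadic group of order divisible by $p^2$. Then $(\Aut(S),S)$ has an equivariant equivalence.
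\end{lem}

\begin{proof}
The only simple groups of Lie type in characteristic $p$ with abelian Sylow $p$-subgroups are the groups $\PSL_2(p^n)$. So Theorems \ref{thm:cross} and \ref{thm:SL2} cover the groups of Lie type.

For the other groups, $\Out(S)$ is a $2$-group, and we apply Lemma \ref{lem:coprime}. If $S$ is alternating, Marcus \cite{Ma04} has deduced from the theorem of Chuang and Rouquier \cite{ChR} a splendid Rickard complex that is stable under automorphisms. If $S$ is sporadic, its Sylow $p$-subgroups have order $p$. Indeed, for $p\geqslant13$, the order of a sporadic group is divisible by $p^2$ only for the Monster and $p=13$, where the Sylow subgroups are not abelian. We then take Rouquier's two-term splendid complex for cyclic blocks \cite{Ro98}, which is compatible with $p'$-groups of outer automorphisms (\cite{Ma96}, \cite[\S3.3.1]{CrR}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
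Let $e$ be a block of $G$ that covers the principal block of $H$. Its Harris--Kn\"orr correspondent is $\br_Q(e)$. The group $O_{p'}(H)$ and its intersection with $N_G(Q)$ lie in the kernels of these two blocks, so we may assume that $O_{p'}(H)=1$.

Then $O^{p'}(H)=O_p(H)\times H_1$, where $H_1$ is a direct product of non-abelian simple groups \cite[\S5]{FH}. The subgroup $H_1$ is normal in $G$, and $e$ covers its principal block. Set $Q_1=Q\cap H_1$, so that $Q=O_p(H)\times Q_1$. We have $N_G(Q_1)=N_G(Q)$ and $\br_{Q_1}(e)=\br_Q(e)$. The first statement follows from Lemmas \ref{lem:simple}, \ref{lem:product} and \ref{lem:blocks}, applied to $H_1$.

The second statement is the case $H=O^p(G)$, since principal blocks correspond by Brauer's third main theorem.
\end{proof}

For Theorem \ref{thm:fusion}, we need two further consequences of the classification. Let $S$ be a non-abelian simple group with a Sylow $p$-subgroup $T\neq1$.
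\begin{itemize}
\item (Flores and Foote \cite{FF}.) Let $1<A<T$ be strongly closed in $T$ with respect to $S$. Then $T$ is abelian and $A\geqslant\Omega_1(T)$; or $S=\PSU_3(p^n)$; or $p\leqslant11$ and $S$ is sporadic.
\item (Gross \cite{Gr}.) An automorphism of $S$ of $p$-power order that centralises $T$ is inner.
\end{itemize}

\begin{lem}
\label{lem:component}
Let $G$ and $P$ be as in Theorem \ref{thm:fusion}. Assume that $O_{p'}(G)=1$ and that $P$ is not normal in $G$. Then some component $L$ of $G$ is simple, has abelian Sylow $p$-subgroups, and satisfies $P\cap L\neq1$.
\end{lem}

\begin{proof}
Let $D$ be a Sylow $p$-subgroup of $N_G(P)$, and let $E$ be the product of the components of $G$. By control of fusion, every term of the upper central series of $P$ is strongly closed in $D$. Suppose that no component has the required properties.

Let $A$ be $P$ or $P\cap E$. We claim that if $A$ normalises a component $L$ and induces inner automorphisms on it, then $[A,L]=1$. If not, consider the first term of the upper central series of $P$ whose intersection with $A$ acts non-trivially on $L$. The image of this intersection under the surjection $LA\to L/Z(L)$ is a non-trivial abelian strongly closed subgroup. By the theorem of Flores and Foote, $L/Z(L)$ has abelian Sylow $p$-subgroups. For $p\geqslant5$, its Schur multiplier is then a $p'$-group, so $L$ is simple.

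Set $T=D\cap L$. We have $LA=L\times C_{LA}(L)$, and the second factor is a $p$-group. So $N_L(T)$ normalises $TA=T\times C_{LA}(L)$, and hence the strongly closed subgroup $A$. Thus $[A,N_L(T)]\leqslant P\cap L=1$. But $C_T(N_L(T))=1$ by transfer, so $A$ centralises $L$. This proves the claim.

The claim for $A=P\cap E$ gives $P\cap E\leqslant Z(E)$. Then $[P,D\cap E]\leqslant Z(E)$. So $P$ normalises each component and, by the theorem of Gross, induces inner automorphisms on it. The claim for $A=P$ now gives $[P,E]=1$.

Set $O=O_p(G)$. The generalised Fitting subgroup of $G$ is $OE$, so $[C_G(O),P]\leqslant C_G(OE)\leqslant O$. Hence $C_G(O)$ normalises $OP$, and therefore $P$. By control of fusion, $G=C_G(O)N_G(P)$. So $P$ is normal in $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fusion}]
We argue by induction on $|G|$. Factoring out $O_{p'}(G)$ changes neither the assumptions nor the two principal blocks. So we may assume that $O_{p'}(G)=1$, and that $P$ is not normal in $G$. Let $D$ be a Sylow $p$-subgroup of $N_G(P)$.

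Let $H\neq1$ be the product of all the components with the properties of Lemma \ref{lem:component}. If $E$ is the product of all components, then $G=EN_G(D\cap E)$, and $N_G(D\cap E)$ normalises the strongly closed subgroup $P\cap E$. So $H$ is normal in $G$. Set
\[
Q=D\cap H,\qquad G_1=N_G(\Omega_1(Q)).
\]
By the theorem of Flores and Foote, $\Omega_1(Q)=\Omega_1(P\cap H)$. Hence $N_G(P)\leqslant G_1<G$.

A $p'$-automorphism of the abelian group $Q$ that is trivial on $\Omega_1(Q)$ is trivial. By Burnside's theorem, $C_H(\Omega_1(Q))$ has a normal $p$-complement $M$. The Frattini argument gives $G_1=MN_G(Q)$. So the principal blocks of $G_1$ and $N_G(Q)$ are splendidly Morita equivalent. By Theorem \ref{thm:normal}, they are splendidly Rickard equivalent to the principal block of $G$.

Finally, $G_1\cap H=MN_H(Q)$ is $p$-solvable, and $G_1/(G_1\cap H)\cong G/H$. So $G_1$ and $P$ satisfy the assumptions of the theorem. By induction, the principal blocks of $G_1$ and $N_G(P)$ are splendidly Rickard equivalent, and we compose the two equivalences.
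\end{proof}

\begin{thebibliography}{Ma96}
\small

\bibitem[BBM]{BBM} A. Beilinson, R. Bezrukavnikov, I. Mirkovi\'c, Tilting exercises, \emph{Mosc. Math. J.} 4 (2004).

\bibitem[Bi]{Bi} E. Biland, Strong fusion control and stable equivalences, arXiv:1308.5477.

\bibitem[Bon]{Bo} C. Bonnaf\'e, \emph{Representations of $\mathrm{SL}_2(\mathbb F_q)$}, Springer, 2011.

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat, R. Rouquier, Derived categories and Deligne--Lusztig varieties II, \emph{Ann. of Math.} 185 (2017).

\bibitem[Bou]{Bouc} S. Bouc, R\'esolutions de foncteurs de Mackey, \emph{Proc. Sympos. Pure Math.} 63 (1998).

\bibitem[BZ]{BZ} S. Bouc, A. Zimmermann, On a question of Rickard on tensor products of stably equivalent algebras, \emph{Exp. Math.} 26 (2017).

\bibitem[Br]{Br} M. Brou\'e, Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees, \emph{Ast\'erisque} 181--182 (1990).

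\bibitem[BM]{BM} M. Brou\'e, J. Michel, Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees, \emph{Progr. Math.} 141 (1997).

\bibitem[CE]{CE} M. Cabanes, M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem[ChR]{ChR} J. Chuang, R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} 167 (2008).

\bibitem[Co]{Co} S. Cotner, Base change and the Mackey formula in Deligne--Lusztig theory, arXiv:2609.22331.

\bibitem[CrR]{CrR} D. Craven, R. Rouquier, Perverse equivalences and Brou\'e's conjecture, \emph{Adv. Math.} 248 (2013); arXiv:1010.1378.

\bibitem[DL]{DL} P. Deligne, G. Lusztig, Representations of reductive groups over finite fields, \emph{Ann. of Math.} 103 (1976).

\bibitem[Di]{Di} F. Digne, Descente de Shintani et restriction des scalaires, \emph{J. London Math. Soc.} 59 (1999).

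\bibitem[DP]{DP} A. Dold, D. Puppe, Homologie nicht-additiver Funktoren. Anwendungen, \emph{Ann. Inst. Fourier} 11 (1961).

\bibitem[Et]{Et} A. Eteve, On the Brou\'e--Digne--Michel conjectures: disjointness of the cohomology groups, arXiv:2611.16017.

\bibitem[FF]{FF} R. Flores, R. Foote, Strongly closed subgroups of finite groups, \emph{Adv. Math.} 222 (2009).

\bibitem[FH]{FH} P. Fong, M. Harris, On perfect isometries and isotypies in finite groups, \emph{Invent. Math.} 114 (1993).

\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[Gr]{Gr} F. Gross, Automorphisms which centralize a Sylow $p$-subgroup, \emph{J. Algebra} 77 (1982).

\bibitem[HN]{HN} X. He, S. Nie, Minimal length elements of finite Coxeter groups, \emph{Duke Math. J.} 161 (2012).

\bibitem[HKK]{HKK} M. Holloway, S. Koshitani, N. Kunugi, Blocks with nonabelian defect groups which have cyclic subgroups of index $p$, \emph{Arch. Math.} 94 (2010).

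\bibitem[HZZ]{HZZ} X. Hu, K. Zhang, Y. Zhou, Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks, arXiv:2602.20613.

\bibitem[Ma96]{Ma96} A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, \emph{J. Algebra} 184 (1996).

\bibitem[Ma04]{Ma04} A. Marcus, Brou\'e's abelian defect group conjecture for alternating groups, \emph{Proc. Amer. Math. Soc.} 132 (2004).

\bibitem[Ok]{Ok} T. Okuyama, Derived equivalences in $\mathrm{SL}(2,q)$, preprint, 2000.

\bibitem[Ri94]{Ri94} J. Rickard, Finite group actions and \'etale cohomology, \emph{Publ. Math. IH\'ES} 80 (1994).

\bibitem[Ri96]{Ri96} J. Rickard, Splendid equivalences: derived categories and permutation modules, \emph{Proc. London Math. Soc.} 72 (1996).

\bibitem[Ro98]{Ro98} R. Rouquier, The derived category of blocks with cyclic defect groups, \emph{Lecture Notes in Math.} 1685 (1998).

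\bibitem[Ro01]{Ro01} R. Rouquier, Block theory via stable and Rickard equivalences, in \emph{Modular representation theory of finite groups}, de Gruyter, 2001.

\bibitem[Ro22]{Ro22} R. Rouquier, Modular representations of finite groups and Lie theory, arXiv:2202.08451.

\bibitem[Wa]{Wa} A. Watanabe, The number of irreducible Brauer characters in a $p$-block of a finite group with cyclic hyperfocal subgroup, \emph{J. Algebra} 416 (2014).

\bibitem[Yo]{Yo} Y. Yoshii, Brou\'e's conjecture for the nonprincipal block of $\mathrm{SL}(2,q)$ with full defect, \emph{J. Algebra} 321 (2009).

\end{thebibliography}

\end{document}
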